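# Khovanov–Rozansky homology is homotopy coherently functorial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathfrak{gl}_N$ tangle homology lifts, uniquely up to contractible choice, to a functor on the $(\infty,2)$-category of tangles and embedded surfaces. We then prove that complexes of $\mathfrak{gl}_N$ foams form a framed $E_2$-monoidal $(\infty,2)$-category, in a unique way compatible with this functor. Hence the Khovanov–Rozansky complex is an $E_3$-monoidal functor on the $\infty$-category of links in $\mathbb R^3$, and families of cobordisms of every dimension act on it. The main tool is a coherence theorem that needs no classification of higher movie moves.

## 1. Introduction

### What was known

Khovanov homology is functorial up to sign under cobordisms [J, BN]. The sign was fixed in [Ca, CMW, Bl]. Beliakova, Hogancamp, Putyra and Wehrli [BHPW] fixed it for every tangle theory that factors through Bar-Natan's category. Ehrig, Tubbenhauer and Wedrich [ETW] proved functoriality for $\mathfrak{gl}_N$. Morrison, Walker and Wedrich [MWW] extended it to $S^3$, and Queffelec [Q] extended the $\mathfrak{gl}_2$ case to knotted foams.

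These theorems take values in a homotopy category. They say that isotopic cobordisms induce homotopic chain maps, but they do not provide coherent homotopies. Coherent homotopies are wanted for cabling, for categorified skein algebras and for chain-level field theories [QW; LMRSW, §1; We].

The strongest coherent result I know is due to Liu, Mazel-Gee, Reutter, Stroppel and Wedrich [LMRSW]. They show that complexes of Soergel bimodules over a $\mathbb Q$-algebra form an $E_2$-monoidal $(\infty,2)$-category. This covers braids, but not cups, caps or links. Goertz, Marino and Wedrich [GMW] constructed the monoidal 2-category of $\mathfrak{gl}_N$ foams. They stated the expectation that its complexes form an $E_2$-monoidal $(\infty,2)$-category "that controls the general linear link homology theories on the chain level". We prove this.

### Results

Let $\mathrm{Tang}$ be the $(\infty,2)$-category whose objects are finite signed subsets of a disc, whose 1-morphisms are oriented tangles, and whose spaces of 2-morphisms are the spaces of embedded oriented cobordisms. It is an algebra over the framed little discs operad $fE_2$. We write $h\mathcal D$ for the homotopy 2-category of $\mathcal D$. A cobordism lies in a 4-ball, so it has a *boundary link* in $S^3$.

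**Theorem 1 (coherence).** *Let $\mathcal D$ be an $(\infty,2)$-category, possibly graded, and let $Z\colon h\mathrm{Tang}\to h\mathcal D$ be a 2-functor. Suppose that, for every cobordism $W$ whose boundary link is an unlink, the component of $Z(W)$ in its space of 2-morphisms is contractible. Then the space of lifts of $Z$ to a functor $\mathrm{Tang}\to\mathcal D$ is contractible. If $\mathcal D$ and $Z$ are monoidal, the space of monoidal lifts is contractible too.*

Fix $N\ge2$. Let $\mathcal C$ be the monoidal $(\infty,2)$-category of bounded complexes of equivariant $\mathfrak{gl}_N$ foams, with all labels, locally idempotent completed. Integer coefficients are allowed.

**Theorem 2 (coherent functoriality).** *The Khovanov–Rozansky functor $h\mathrm{Tang}\to h\mathcal C$ has a contractible space of lifts to a monoidal functor $Z\colon\mathrm{Tang}\to\mathcal C$. The same holds for tangles colored by exterior powers.*

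**Theorem 3 (braiding).** *The monoidal structures of $\mathcal C$ and of the uncolored functor $Z$ extend to $fE_2$-structures. The space of such simultaneous extensions is contractible.*

**Corollary 4.** *The Khovanov–Rozansky complex is an $E_3$-monoidal functor from the $\infty$-category of links in $\mathbb R^3$ and embedded cobordisms to the $\infty$-category of graded chain complexes. In particular, a class in $H_j$ of the space of cobordisms from $L$ to $L'$ induces a map of cohomological degree $-j$ on link homology. These higher operations do not all vanish, even for Khovanov homology.*

All of this persists under base change, so it applies to the ordinary, Bar-Natan and Lee theories. I do not prove coherent functoriality in $S^3$, which a chain-level version of the 4-manifold invariants of [MWW] would also need.

### Sources of ideas

Bar-Natan [BN] and Clark–Morrison–Walker [CMW] checked movie moves up to scalars by using that their boundaries are very simple, in fact unlinks. Theorem 1 turns this observation into a local-to-global principle in all dimensions. The use of discrete morphism spaces to obtain coherence is central in [LMRSW]. Checking identities in a Lee–Gornik deformation follows [Bl, ETW].

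## 2. Conventions and quoted results

### 2.1. Higher categories

Let $k$ be $\mathbb Z$ or $\mathbb C$. Put
$$R=k[\lambda_1,\dots,\lambda_N]^{S_N},\qquad \deg\lambda_i=2,\qquad P(x)=\prod_i(x-\lambda_i).$$
Complexes are graded cohomologically. Shifts of the internal grading are suppressed.

We use enriched $\infty$-categories as in [GH, LMRSW]. An $(\infty,2)$-category is *graded* if its 2-morphisms form $\mathbb Z$-graded spaces. Its *nerve* is the 2-fold Segal space with the objects and 1-morphisms of its degree zero part, and with all homogeneous 2-morphisms. Graded functors are degree-preserving maps of nerves.

An $(\infty,2)$-category is *linear* if its 2-morphisms form objects of the derived $\infty$-category of graded $R$-modules. It has an underlying graded $(\infty,2)$-category, in which $\pi_i$ of a space of 2-morphisms is a homogeneous part of $H^{-i}$. The left adjoint of this construction is written $R[-]$.

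The functor $\mathrm{St}$ adds shifts, cones and retracts to all hom-categories. It is a localization onto the *locally stable* linear $(\infty,2)$-categories. Both $R[-]$ and $\mathrm{St}$ are symmetric monoidal.

We also use the following fact [Hi, RZ]. The enriched presheaf functor $\mathrm{PSh}$ is symmetric monoidal. It identifies $\mathrm{Map}(\mathcal D,\mathcal E)$ with a union of components of the space of cocontinuous enriched functors $\mathrm{PSh}\,\mathcal D\to\mathrm{PSh}\,\mathcal E$, namely those that preserve representables.

### 2.2. Tangles

Let $\Omega$ be an open subset of the open unit disc $\mathbb D$, with coordinates $(y,z)$. Let $\Psi(\Omega)$ be the space of oriented smooth surfaces $W\subset\mathbb R^2\times\Omega$ that are closed subsets of $\mathbb R^4$. It has the topology of smooth convergence on compact sets [GRW]. The projection $\pi=(s,t)\colon W\to\mathbb R^2$ is proper.

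A *grid* is a tuple $g=(s_0\le\dots\le s_m;\ t_0\le\dots\le t_n)$. Its rectangle is $|g|=[s_0,s_m]\times[t_0,t_n]$. It is *regular* for $W$ if:

- (R1) $\pi$ is a local diffeomorphism above each segment $\{s_i\}\times[t_0,t_n]$;
- (R2) $t$ has no critical point above any segment $[s_0,s_m]\times\{t_j\}$.

These are open conditions. The pairs $(W,g)$ with $g$ regular form a bisimplicial space $X(\Omega)_{m,n}$. This is the standard 2-fold Segal space of embedded bordisms [L1, §§2.2, 4.4; CS; SP]. By definition, $X(\mathbb D)$ presents $\mathrm{Tang}$.

For disjoint discs, the map $X(\bigsqcup\Omega_i)\to\prod X(\Omega_i)$ is a levelwise equivalence. This gives the $fE_2$-structure. We grade $\mathrm{Tang}$ by giving $W\colon T\to T'$ the degree $(1-N)\big(\chi(W)-\tfrac12|\partial T|\big)$.

The boundary link of a $(1,1)$-cell $(W,g)$ is
$$W\cap(\partial|g|\times\mathbb D)\ \subset\ \partial(|g|\times\overline{\mathbb D})\cong S^3.$$
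If $|g|$ is degenerate, we first enlarge it slightly. The isotopy class of this link is locally constant on $X_{1,1}$. For the identity of a tangle $T$ it is the double of $T$.

A $(1,0)$-cell, or *edge*, is **simple** if its double is an unlink. A $(1,1)$-cell is **simple** if its boundary link is an unlink and its top and bottom edges are simple. The empty link counts as an unlink.

### 2.3. Foams

Let $\mathbb F$ be the graded $R$-linear monoidal 2-category of $\mathfrak{gl}_N$ webs and foams [RW, QR, ETW, GMW], and put $\mathcal C=\mathrm{St}(\mathbb F)$. Edges with label 1 are *thin*. A *word* is a tensor product of the thin objects $\uparrow$ and $\downarrow$. Let $I=\mathrm{id}_{\uparrow\uparrow}$, and let $B$ be the wide edge, which merges two thin strands and splits them again. We quote the following facts from these sources.

**(F1)** $\mathbb F$ has duals and adjoints. Its 2-morphism modules are free over $R$, with graded ranks given by the Murakami–Ohtsuki–Yamada (MOY) calculus. The MOY relations hold as direct sum decompositions, and every closed web is a sum of shifted empty webs. A dot on a thin strand satisfies $P(x)=0$. For a word $Y$, the algebra $\mathrm{End}(\mathrm{id}_Y)$ is a tensor power of $R[x]/P(x)$.

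**(F2)** The composite of the zip $I\to B$ and the unzip $B\to I$ is $\pm(x_1-x_2)$. The polynomial $(P(x_1)-P(x_2))/(x_1-x_2)$ in the two incoming dots acts by zero on $B$. By the rank formula in (F1), the degree zero part of $\mathrm{End}(B\otimes\mathrm{id}_Y)$ is $k$, and likewise for $\mathrm{id}_Y\otimes B$.

**(F3)** There is a graded monoidal 2-functor $Z\colon h\mathrm{Tang}\to h\mathcal C$, also for colored tangles. It sends flat tangles and Morse moves to the corresponding webs and foams. It sends the two upward crossings $\sigma_\pm$ to
$$Z\sigma_+=[\,I\to B\,],\qquad Z\sigma_-=[\,B\to I\,],$$
with $I$ in degree zero. Dots pass through crossings up to homotopy.

Fact (F3) is the functoriality theorem of [ETW], stated there in the language of canopolises. That paper works over $\mathbb C$ and explains why the proof also works over $\mathbb Z$.

In $h\mathrm{Tang}$, objects have duals and 1-morphisms have adjoints. A monoidal functor preserves them. So for parallel tangles $T,T'$ with boundary link $L$ there is a *bending isomorphism*
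$$H^*\mathcal C(\emptyset,ZL)\ \xrightarrow{\ \cong\ }\ H^*\mathcal C(ZT,ZT').\tag{2.1}$$
It preserves cohomological degree. It is given by tensoring and composing with identities and with images of cobordisms.

## 3. The coherence theorem

Write $X=X(\Omega)$. Fibers and spaces of sections are meant in the homotopical sense.

**Proposition 3.1.** *Let $E\to X$ be a map of 2-fold Segal spaces. Suppose its fibers are contractible over all points of $X_{0,0}$ and over all simple points of $X_{1,0}$ and $X_{1,1}$. Then its space of sections is contractible.*

We will write $X$ as a colimit of pasting diagrams made of simple cells.

### 3.1. Tame surfaces

Call $W$ *tame* at $p$ if the germ of $\pi$ at $p$ has finite multiplicity and the germ of $t$ has finite Milnor number. Then $p$ is isolated in its fiber, and $t$ has no critical point other than possibly $p$ near $p$. Tameness is an open condition on $(W,p)$. So the pairs $(W,g)$ with $W$ tame above $|g|$ form a levelwise open subobject $X^{\rm tame}\subset X$.

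**Lemma 3.2.** *The inclusion $X^{\rm tame}\to X$ is a levelwise weak equivalence.*

*Proof.* We use Tougeron's theorem that finite contact determinacy holds in general [Wa, §5]. Applied to germs $\mathbb R^2\to\mathbb R^2$ and $\mathbb R^2\to\mathbb R$, it says this: for every $d$ there is an $r$ such that the $r$-jets of non-tame germs lie in an algebraic set of codimension greater than $d$.

Take a map $(D^l,S^{l-1})\to(X_{m,n},X^{\rm tame}_{m,n})$. After an arbitrarily small homotopy it is a smooth family of surfaces, whose total space has dimension $l+2$. Apply jet transversality with $d=l+2$. An arbitrarily small perturbation of the embeddings then makes every member tame above its rectangle. By openness, these homotopies keep $S^{l-1}$ inside $X^{\rm tame}_{m,n}$. ∎

### 3.2. Small cells are simple

**Lemma 3.3.** *Let $W$ be tame above $(s_*,\tau)$. There is $\eta>0$ with the following property. Let $a<b$ lie within $\eta$ of $s_*$, and let $(a,\tau)$ and $(b,\tau)$ be regular values of $\pi$. Then for all $t'\le\tau\le t''$ sufficiently close to $\tau$, the grid $(a,b;t',t'')$ satisfies (R1). If it also satisfies (R2), the resulting cell is simple.*

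*Proof.* Condition (R1) holds by openness. Put $Q=[a,b]\times[t',t'']$. We use two observations.

(i) Parts of a cell that lie over disjoint discs in the $(y,z)$-plane have boundary links split from one another. So they can be treated separately.

(ii) A tangle of arcs that is embedded by the projection to the $(y,z)$-plane is simple. Indeed, an isotopy of that plane moves the images of the arcs into a line. The double then lies in a 2-sphere.

The fiber over $(s_*,\tau)$ is finite. By properness and (i), we may replace $W$ by an arbitrarily small neighborhood of one point $p$ of this fiber.

*Case 1: $dt\ne0$ at $p$.* The cell shrinks through regular grids to the identity of the edge over $[a,b]\times\{\tau\}$. This edge is part of a short arc on which one of $s,y,z$ has nonzero derivative. If $s$ does, the edge is a one-strand braid. Otherwise (ii) applies.

*Case 2: $dt=0$ and $ds\neq0$ at $p$.* Either $(s,y)$ or $(s,z)$ is a system of coordinates on $W$; say $(s,y)$. Deforming $z$ linearly to a constant is an isotopy that does not change $\pi$. Afterwards the boundary link and the doubles of both edges lie in 2-spheres, so they are unlinks.

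*Case 3: $ds=dt=0$ at $p$.* Now $W$ is the graph of a map $\pi\colon\Delta\to\mathbb R^2$, where $\Delta$ is a small disc in the $(y,z)$-plane on which $p$ is the only critical point of $t$. The compact surface $S=\pi^{-1}(Q)$ lies in the interior of $\Delta$. Let $\Gamma=S\cap\{t=\tau\}$.

The set $\Gamma$ does not separate the plane. Otherwise $t$ would be nonconstant on a bounded complementary component and equal to $\tau$ on its frontier. It would have an extremum there with value different from $\tau$, which would be a second critical point.

As $[t',t'']$ shrinks towards $\tau$, the surfaces $S$ shrink to $\Gamma$. The inclusions between them are homotopy equivalences, since no critical value of $t$ is crossed and (R1) holds along the sides. Continuity of Čech cohomology and Alexander duality give $H^1(S)=\check H^1(\Gamma)=0$. So $S$ is a disjoint union of discs, and by (i) we may assume it is one disc.

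The boundary link is the graph of a map $\partial S\to\partial Q$. It is a curve of type $(d,1)$ on the standard torus $\partial Q\times\partial S$, hence an unknot. Each of the two edges is either a union of arcs of $\partial S$, in which case (ii) applies, or all of $\partial S$. In the latter case, deforming $s$ to a constant shows that the edge is a single unknotted circle. ∎

### 3.3. Brickworks

A *brickwork* $\Sigma$ consists of:

- *levels* $\tau_0<\dots<\tau_r$;
- finite nonempty sets $G_0,\dots,G_r\subset\mathbb R$ of *cuts*;
- nonempty subsets $V_j\subset G_{j-1}\cap G_j$, for $1\le j\le r$.

We require all the $G_j$ and $V_j$ to have the same minimum $a$ and maximum $b$. The rectangle of $\Sigma$ is $[a,b]\times[\tau_0,\tau_r]$.

A grid is *carried* by $\Sigma$ if its $t$-coordinates are levels, say $t_0=\tau_p$ and $t_n=\tau_q$, and its $s$-coordinates lie in $G_p\cap V_{p+1}\cap\dots\cap V_q$. The carried grids form a bisimplicial set $\langle\Sigma\rangle$.

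Call $\Sigma$ *regular* for $W$ if $\{W\}\times\langle\Sigma\rangle\subset X^{\rm tame}$. Call it *simple* for $W$ if in addition the following *elementary cells* are simple:

- the edges $(c,c';\tau_j)$, with $c,c'$ consecutive in $G_j$;
- the bricks $(c,c';\tau_{j-1},\tau_j)$, with $c,c'$ consecutive in $V_j$.

**Lemma 3.4.** *Take finitely many brickworks that are regular for $W$ and have the same rectangle. Some brickwork that is simple for $W$ carries all of their grids.*

*Proof.* Let the rectangle be $[a,b]\times[c,d]$. Only finitely many critical points of $t$ lie above it. Call their heights *critical*.

For $\tau\in[c,d]$, let $C(\tau)$ be the finite set of $s$ for which $(s,\tau)$ lies on a vertical segment, possibly degenerate, of one of the given grids. These points are regular values of $\pi$. Regular values are dense in $[a,b]\times\{\tau\}$, by Sard's theorem for $s$ on the smooth part of the level curve.

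By Lemma 3.3 and a Lebesgue number argument, there are a finite set $V(\tau)$ with $C(\tau)\subset V(\tau)\subset[a,b]$ and a number $h(\tau)>0$ with the following property. Consecutive points of $V(\tau)$ cut out simple cells between any noncritical heights $t'\le\tau\le t''$ within $h(\tau)$ of $\tau$.

Choose noncritical heights $c=\tau_0<\dots<\tau_r=d$ that include all the given levels, together with tags $\xi_j\in[\tau_{j-1},\tau_j]$ satisfying $\tau_j-\tau_{j-1}<h(\xi_j)$. To do so, put a short interval around each critical height and apply Cousin's lemma to the remaining intervals.

Set $V_j=V(\xi_j)$. By Lemma 3.3 again, we can enlarge $C(\tau_j)\cup V_j\cup V_{j+1}$ to a set $G_j$ whose elementary edges are simple. ∎

**Lemma 3.5.** *If $\Sigma$ is simple for $W$, the space of sections of $E$ over $\{W\}\times\langle\Sigma\rangle$ is contractible.*

*Proof.* Let $A\subset\langle\Sigma\rangle$ consist of the grids that use one level or two consecutive levels. For fixed $s$-coordinates, $\langle\Sigma\rangle$ is a disjoint union of simplices in the $t$-direction, and $A$ is the union of their spines. Since $E$ and $X$ are Segal in the $t$-direction, restricting sections to $A$ is an equivalence.

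The bisimplicial set $A$ is built from the representables $\Delta^{G_j}\boxtimes\Delta^0$ by attaching each $\Delta^{V_j}\boxtimes\Delta^1$ along its two copies of $\Delta^{V_j}\boxtimes\Delta^0$. The space of sections over a representable is a fiber of $E\to X$. By the Segal condition in the $s$-direction and the constancy of $E_{0,\bullet}$ and $X_{0,\bullet}$, each of these fibers is a limit of fibers over elementary cells and objects. So it is contractible. A limit of contractible spaces is contractible. ∎

### 3.4. From brickworks to all surfaces

Let $O\subset\Psi(\Omega)$ be open and let $\Sigma$ be a brickwork. Let $\varepsilon>0$ be less than half the distance between any two distinct cuts, and between any two distinct levels. Let $U(O,\Sigma,\varepsilon)$ consist of the pairs $(W,g)$ in which $W\in O$ and each coordinate of $g$ differs by less than $\varepsilon$ from that of a grid carried by $\Sigma$. This carried grid is unique; call it the *rounding* of $g$.

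Call $U(O,\Sigma,\varepsilon)$ a *chart* if it lies in $X^{\rm tame}$ and $\Sigma$ is simple for every $W\in O$. Charts are levelwise open subobjects. If $\Sigma$ is simple for one surface $W$, we get a chart for all sufficiently small $O\ni W$ and $\varepsilon$.

The grids with a given rounding form a convex set. Hence $O\times\langle\Sigma\rangle\to U(O,\Sigma,\varepsilon)$ is a levelwise equivalence. By Lemma 3.5, *the space of sections of $E$ over any chart is contractible.*

**Lemma 3.6.** *$X^{\rm tame}$ is the homotopy colimit of the poset of charts, ordered by inclusion.*

*Proof.* We apply Lurie's Seifert–van Kampen theorem [L2, Theorem A.3.1] in each bidegree. It says that a space is the homotopy colimit of a diagram of open subsets if, for each point, the subdiagram of sets containing that point has weakly contractible nerve.

So fix $w=(W,g)\in X^{\rm tame}_{m,n}$. The grid $g$ is itself a regular brickwork, so by Lemma 3.4 some chart contains $w$. Let $\mathcal U$ be a finite nonempty set of charts containing $w$. It suffices to show that the inclusion of $\mathcal U$ into the poset of all charts containing $w$ is null-homotopic.

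Choose presentations $U(O,\Sigma,\varepsilon)$ of the members of $\mathcal U$. Let $F_s\subset[s_0,s_m]$ consist of the $s$-coordinates of $g$ and all cuts of these brickworks that lie in this interval. Define $F_t\subset[t_0,t_n]$ in the same way from the levels.

For $U=U(O,\Sigma,\varepsilon)\in\mathcal U$, consider the grids $g'$ with coordinates in $F_s$ and $F_t$ such that $(W,g')\in U$. They are exactly the grids carried by the following brickwork $\Sigma_U$.

- Its levels are the points of $F_t$ that round to levels of $\Sigma$.
- At a level that rounds to $\tau_j$, its cuts are the points of $F_s$ that round into $G_j$. It has the same cuts between two such levels.
- Between consecutive levels that round to $\tau_{j-1}$ and $\tau_j$, its cuts are the points of $F_s$ that round into $V_j$.

Since $w\in U$, this brickwork carries $g$ and has rectangle $|g|$.

By the choice of $F_s$ and $F_t$, consecutive coordinates of $\Sigma_U$ round to equal or consecutive coordinates of $\Sigma$. So each elementary cell of $\Sigma_U$ is joined by a path in $U$ to one of three things: an elementary cell of $\Sigma$, the identity of an elementary edge, or a cell of width zero. All of these are simple. Thus $\Sigma_U$ is simple for $W$.

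By Lemma 3.4, some simple brickwork $\Sigma_\infty$ carries the grids of all the $\Sigma_U$. For sufficiently small $O'\ni W$ and $\delta$, we get inclusions of charts containing $w$:
$$U\ \supset\ U(O',\Sigma_U,\delta)\ \subset\ U(O',\Sigma_\infty,\delta)\qquad(U\in\mathcal U).$$
The middle term is monotone in $U$, by the description of its grids. The right term is constant. This is the required null-homotopy. ∎

By Lemmas 3.2 and 3.6, the space of sections over $X$ is the limit of the contractible spaces of sections over charts. This proves Proposition 3.1. ∎

### 3.5. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Let $E\to X(\mathbb D)$ be the pullback along $Z$ of the map of nerves induced by $\mathcal D\to h\mathcal D$. Its sections are the lifts of $Z$. Its fibers are as follows.

- Over an object $A$, the fiber is the double delooping of the identity component of $\mathrm{End}(\mathrm{id}_{ZA})$. This is contractible, because the identity of an identity tangle has an unlink as its boundary.
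- Over an edge $T$, the fiber is therefore the delooping of the identity component of $\mathrm{End}(ZT)$. This is contractible if $T$ is simple.
- Over a simple cell $W$, the fiber is therefore the component of $Z(W)$, which is contractible.

So Proposition 3.1 applies.

Now let $\Omega$ be a union of $n$ discs. Forgetting the part of a simple cell that lies over some of the discs leaves a simple cell. The same argument therefore gives:

$(*)$ Let $\mathrm{Tang}^n\to\mathrm{Tang}$ forget some factors and multiply the others. Its composite with $Z$ has a contractible space of lifts to $\mathcal D$.

A monoidal functor is a map of simplicial objects $\mathrm{Tang}^\bullet\to\mathcal D^\bullet$. The space of monoidal lifts is thus a limit, over the twisted arrow category of $\Delta$, of spaces of lifts of the maps $\mathrm{Tang}^n\to\mathrm{Tang}^l\to(h\mathcal D)^l$. Each of these is a product of $l$ spaces as in $(*)$. So the limit is contractible. ∎

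*Proof of Theorem 2.* The homology of an unlink lies in cohomological degree zero. By (2.1), the space of 2-morphisms $ZT\to ZT'$ is discrete whenever the boundary link is an unlink. So Theorem 1 applies. Labels on the components of $W$ play no role in this section, so the colored case is the same. ∎

## 4. The braiding

Put $\mathcal T=\mathrm{St}(R[\mathrm{Tang}])$. It is an $fE_2$-algebra, and Theorem 2 gives a monoidal linear functor $Z\colon\mathcal T\to\mathcal C$. We show that the $fE_2$-structure descends along $Z$.

### 4.1. Wide edges as cones of tangles

The tangles $\sigma_\pm$ and $I$ have an unknot as their boundary link. Let $b_+\colon\sigma_+\to I$ and $b_-\colon I\to\sigma_-$ be the standard discs that it bounds.

By (2.1), $Z(b_+)$ generates the lowest degree part of $H^0\mathcal C(Z\sigma_+,I)\cong R[x]/P(x)$. By (F3), this module is also a quotient of $\mathrm{End}(I)$, generated by the projection $[I\to B]\to I$. So $Z(b_+)$ is a unit multiple of this projection. Similarly, $Z(b_-)$ is a unit multiple of the inclusion of $I$.

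Define $B_\pm$ in $\mathcal T$ by the exact triangles
$$\sigma_+\xrightarrow{b_+}I\to B_+,\qquad B_-\to I\xrightarrow{b_-}\sigma_-.\tag{4.1}$$
Then $ZB_\pm\cong B$. The maps $I\to B_+$ and $B_-\to I$ go to unit multiples of the zip and the unzip.

A *graph* is a 1-morphism of $\mathcal T$ between words that is built from cups, caps and $B_\pm$ by composing and tensoring with identities. A *diagram* may also contain $\sigma_\pm$.

Let $\mathcal W$ have the words as objects, the graphs as 1-morphisms, and the truncations $\tau_{\le0}\mathcal T(f,g)$ as complexes of 2-morphisms. By (4.1), each crossing is a fiber or cofiber of a 2-morphism of $\mathcal W$. Hence:

$(**)$ Every tangle between words is isomorphic in $\mathcal T$ to the image of a 1-morphism of $\mathrm{St}(\mathcal W)$.

Let $\mathbb A\subset\mathbb F$ consist of the words, the images of graphs, and all foams between them. Then $Z$ restricts to a functor $\mathcal W\to\mathbb A$ that is surjective on objects and on 1-morphisms.

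### 4.2. Rigidity

**Lemma 4.1.** *The restriction $\mathrm{Map}(\mathcal C^{\otimes n},\mathcal C)\to\mathrm{Map}(\mathbb A^{\otimes n},\mathcal C)$ is an inclusion of components.*

*Proof.* We first show that $\mathrm{St}(\mathbb A)$ is the full subcategory of $\mathcal C$ on the words. Let $S_a$ merge $a$ thin strands and split them again, so that $S_2=B$. Use the digon relation to split each thick edge of a web into thin strands. This shows that a web between words is a summand of one built from cups, caps and the $S_a$. By the square relation, for $a\geq 3$ the web $S_a$ is a summand of
$$(S_{a-1}\otimes1)\circ(1\otimes B)\circ(S_{a-1}\otimes1).$$
Induction on $a$ proves the claim.

It follows that $\mathrm{PSh}(\mathrm{St}\,\mathbb A)\to\mathrm{PSh}(\mathcal C)$ is fully faithful, where presheaves take values in idempotent complete stable linear categories. To see that it is an equivalence, we show that its right adjoint, restriction, is conservative.

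For each object $A$, merging strands gives a 1-morphism $u\colon A_1\to A$ from a word. It has an adjoint $u^*$, and $\mathrm{id}_A$ is a retract of a shift of $uu^*$. So for any presheaf $F$, the functor $F(u^*)\colon F(A_1)\to F(A)$ has the adjoint $F(u)$, and its image generates under retracts.

Let $F\to F'$ be an equivalence on words. By adjunction it is fully faithful on the image of $F(u^*)$, hence on all of $F(A)$. It is essentially surjective at $A$ by idempotent completeness. So restriction is conservative.

The lemma now follows from the last fact in §2.1. ∎

**Lemma 4.2.** *Let $\mathcal P$ be linear, with complexes of 2-morphisms in degrees $\le0$. Let $G\colon H^0\mathcal P\to H^0\mathcal C$ be a linear 2-functor. Suppose that $\mathcal C(Gf,Gg)$ lies in degree zero for all parallel $f,g$. Then the space of lifts of $G$ to $\mathcal P\to\mathcal C$ is contractible.*

*Proof.* Functors $\mathcal P\to\mathcal C$ are the same as functors $\mathcal P\to\tau_{\le0}\mathcal C$. Pull back $\tau_{\le0}\mathcal C\to H^0\mathcal C$ to $\mathcal P$. The resulting functor is surjective on objects and 1-morphisms, and it is an equivalence on complexes of 2-morphisms. So it is an equivalence. ∎

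For $o\in fE_2(n)$, let $m_o\colon\mathcal T^{\otimes n}\to\mathcal T$ be the corresponding operation, and put $G_o=Z\circ m_o$. Let $\Phi(o)$ be the space of pairs
$$\mu\colon\mathcal C^{\otimes n}\to\mathcal C,\qquad\alpha\colon\mu\circ Z^{\otimes n}\simeq G_o.$$
For parallel $n$-tuples $f,g$ of graphs, such a pair induces a map
$$\mu_*\colon\bigotimes_i\mathbb A(Zf_i,Zg_i)\longrightarrow H^0\mathcal C(G_of,G_og).$$

**Lemma 4.3.** *The space $\Phi(o)$ is discrete, and its points are determined by the maps $\mu_*$.*

*Proof.* Since $fE_2(n)$ is connected, we may assume $o\in E_1(n)$. Write $G=G_o$. It sends a tuple of graphs to their juxtaposition, which is a web.

Let $\Phi'$ be the fiber of
$$\mathrm{Map}(\mathbb A^{\otimes n},\mathcal C)\to\mathrm{Map}(\mathcal W^{\otimes n},\mathcal C)$$
over the restriction $G'$ of $G$. By Lemma 4.2, we can compute $\Phi'$ in ordinary linear 2-categories. There we may replace $\mathbb A^{\otimes n}$ by an equivalent 2-category with the same objects and 1-morphisms as $H^0(\mathcal W^{\otimes n})$. An extension of $G'$ is then just a compatible choice of values on 2-morphisms. So $\Phi'$ is a set of families $\mu_*$.

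It remains to show that $\Phi(o)\to\Phi'$ is an inclusion of components. By Lemma 4.1, it suffices to show that $\mathrm{Aut}(G)\to\mathrm{Aut}(G')$ has contractible fiber over the identity.

This fiber does not change if we replace both groups by the automorphisms that are trivialized on the set of $n$-tuples of words. Both groups can then be computed in ordinary 2-categories: the first by $(*)$ and the second by Lemma 4.2. They are therefore discrete. An element of the first is a family of 2-automorphisms of the 1-morphisms $G(T)$, where $T$ runs through tuples of tangles between words.

Suppose such an element is trivial on $\mathcal W^{\otimes n}$. By the universal property of $\mathrm{St}$, it is trivial on $\mathrm{St}(\mathcal W)^{\otimes n}$. By $(**)$, all of its components are identities. So the homomorphism is injective, as required. ∎

### 4.3. Foams are natural for the braiding and the twist

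The half turn in $fE_2(2)$ and the full rotation in $fE_2(1)$ give the braiding $\beta$ and the twist $\theta$ of $\mathcal T$. Let $\gamma$ be one of $\beta_{-,Y}$, $\beta_{Y,-}$ or $\theta$, where $Y$ is a word.

Then $\gamma$ is a pseudonatural equivalence $F\Rightarrow F'$, where each of $F,F'$ is $-\otimes Y$, $Y\otimes-$ or the identity. These functors are also defined on $\mathcal C$, and they commute with $Z$. For $f\colon A\to A'$ in $\mathcal T$ there is an invertible 2-cell
$$\gamma_f\colon\gamma_{A'}\circ Ff\to F'f\circ\gamma_A.$$

Let $K$ be the fraction field of $k[\lambda_1,\dots,\lambda_N]$. Say that $a\in H^*\mathcal C(Zf,Zg)\otimes_RK$ **slides** if, for every such $\gamma$,
$$Z(\gamma_g)\cdot(1\circ Fa)=(F'a\circ1)\cdot Z(\gamma_f).\tag{4.2}$$

**Proposition 4.4.** *Equation (4.2) holds over $R$ for every foam between graphs.*

*Proof.* The 1-morphisms $\gamma_A$ are invertible. So for graphs, the module in which (4.2) takes place is isomorphic to a module of foams, and is free over $R$. It is therefore enough to show that all foams slide.

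*Step 1: closure properties.* Images of 2-morphisms of $\mathcal T$ slide. Sliding morphisms are closed under linear combinations, both compositions and inverses.

They are also closed under tensoring with identities. Indeed, the hexagon and balancing identities of $\mathcal T$ express $\gamma_{f\otimes\mathrm{id}}$ and $\gamma_{\mathrm{id}\otimes f}$ through the braiding and twist cells of $f$ and through interchange cells. Interchange cells are natural in $\mathcal C$.

A dot on a single strand slides. For $\beta$ this is the last sentence of (F3). For $\theta$ it holds because the twist of a single point is the identity tangle. Hence the idempotents
$$e_i=\prod_{j\ne i}\frac{x-\lambda_j}{\lambda_i-\lambda_j}$$
slide, on any thin edge of any diagram.

A *state* $c$ of a diagram $D$ assigns a pigment in $\{1,\dots,N\}$ to each thin edge, where edges end at crossings and at wide edges. Let $(D,c)$ be the summand of $ZD\otimes_R K$ cut out by the corresponding product of idempotents. Then $ZD\otimes_R K$ is the sum of the $(D,c)$.

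Write $(D,c)\sim(D',c')$ if there is a sliding isomorphism between them, of any cohomological degree. This is an equivalence relation, and it can be applied locally inside a diagram.

*Step 2: the isomorphism $\iota\colon ZB_+\cong B\cong ZB_-$ slides.* For $a=\iota$, both sides of (4.2) are isomorphisms over $R$ of the same degree. By (F2) they differ by a unit $\epsilon\in k$.

Compose $\iota$ with the sliding maps $I\to ZB_+$ and $ZB_-\to I$. The composite is a unit multiple of $x_1-x_2$, and it satisfies (4.2) up to the same factor $\epsilon$. But $x_1-x_2$ slides by Step 1, and it is nonzero over $K$ because $N\ge2$. So $\epsilon=1$.

*Step 3: local relations.* Fix pigments on the four ends in (4.1). The summand of $I$ vanishes unless the outgoing pigments equal the incoming ones. The summand of $\sigma_\pm$ vanishes unless they are interchanged. If all four pigments equal $i$, the summand of $B$ vanishes by (F2), since $P'(\lambda_i)\ne0$.

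The maps in the triangles (4.1), including the connecting maps, slide. Together with Step 2 this gives the following table, where $i\neq j$.

| pigments | vanishing terms | consequence |
|---|---|---|
| $(i,i)\to(i,i)$ | $B_\pm$ | $\sigma_\pm\sim I$ |
| $(i,j)\to(i,j)$ | $\sigma_\pm$ | $B_\pm\sim I$ |
| $(i,j)\to(j,i)$ | $I$ | $\sigma_+\sim B_+\sim B_-\sim\sigma_-$ |
| all others | $I,\ \sigma_\pm$ | $B_\pm=0$ |

In particular, for a graph $f$, every nonzero $(f,c)$ is equivalent to a pigmented tangle.

*Step 4: links.* Let $L$ be a link diagram with $(L,c)\neq0$. Then $c$ is constant on each component.

By the third row of the table we may change crossings between different pigments. Do this so that the pigments lie in separate layers. An isotopy then removes all crossings between different pigments. Its isomorphism slides, and it respects pigments because Reidemeister maps commute with dots up to homotopy.

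By the first row we may smooth the remaining crossings. This leaves pigmented flat circles, which are equivalent to $\emptyset$ by birth cobordisms followed by idempotents. So $(L,c)\sim\emptyset$.

The endomorphisms of $\emptyset$ are scalars, and they slide. Hence every element of $H^*\mathcal C(\emptyset,ZL)\otimes_R K$ slides.

*Step 5.* By (2.1) and Step 1, every morphism between the complexes of two tangles slides. By Step 3, so does every morphism between pigmented graphs. Summing over states proves the proposition. ∎

### 4.4. Proof of Theorem 3

Regard $Z\colon\mathcal T\to\mathcal C$ as an object of the arrow category of locally stable linear $(\infty,2)$-categories. Using endomorphism operads, form the operad
$$\mathcal O=fE_2\times_{\mathrm{End}(\mathcal T)}\mathrm{End}(Z).$$
The monoidal structures of $\mathcal C$ and $Z$ give a map $\rho\colon E_1\to\mathcal O$ over $fE_2$. The space in Theorem 3 is the space of operad sections of $\mathcal O\to fE_2$ that extend $\rho$.

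The fiber of $\mathcal O(n)\to fE_2(n)$ over $o$ is $\Phi(o)$. By Lemma 4.3, this map is a covering.

Call a path in $fE_2(n)$ between points $o,o'\in E_1(n)$ *good* if it transports $\rho(o)$ to $\rho(o')$. Paths inside $E_1(n)$ are good. Good paths are closed under concatenation, reversal, permutations and operadic composition.

At $\rho(o)$, the map $\mu_*$ is the tensor product of foams in the order given by $o$. Transport along a path conjugates $\mu_*$ by the image under $Z$ of the associated pseudonatural equivalence. So by Lemma 4.3, the half turn is good exactly when $Z(\beta_{f,g})$ is natural for foams. This can be checked in one variable at a time, so it holds by Proposition 4.4. The same proposition shows that the full rotation is good.

Up to homotopy, paths between points of $E_1(n)$ are ribbon braids. They are generated by the half turn and the full rotation under the operations above. So every such path is good.

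It follows that $\rho(E_1(n))$ lies in a single component $\mathcal O'(n)$ of $\mathcal O(n)$, and that $\mathcal O'(n)\to fE_2(n)$ is an equivalence. These components form a suboperad, because they are connected and $\rho$ is an operad map. Every section that extends $\rho$ lands in $\mathcal O'$. Since $\mathcal O'\to fE_2$ is an equivalence of operads, the space of such sections is contractible. ∎

## 5. Links and higher operations

*Proof of Corollary 4.* The endomorphisms of the unit object of an $E_2$-monoidal $(\infty,2)$-category form an $E_3$-monoidal $\infty$-category, by Dunn additivity [L2, Theorem 5.1.2.2]. For $\mathrm{Tang}$ this is the $\infty$-category of links. For $\mathcal C$, the unit functor from perfect complexes of graded $R$-modules is $E_3$-monoidal, and it is an equivalence by (F1). So Theorem 3 gives the required functor.

It remains to exhibit a nonzero higher operation. The example is a geometric form of the dot homotopies of Batson and Seed [BS].

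Take $N=2$ and specialize $\lambda_i=0$. Let $L$ be the closure of the braid $\sigma_+^4$. Attach a small trivial handle to $L\times[0,1]$, and move it once around a component of $L$. This is a loop in the space of cobordisms from $L$ to $L$. A handle on a thin sheet acts by $\pm2x$.

Let $x_1,x_2$ be the dots at the bottom of the braid, and let $x_3,x_4$ be the dots directly above them. The standard reduction of the braid complex is
$$Z(\sigma_+^4)\simeq\Big[\,I\to B\xrightarrow{x_1-x_3}B\xrightarrow{x_1-x_4}B\xrightarrow{x_1-x_3}B\,\Big],$$
in degrees $0$ to $4$. Let $\eta$ be the identity of $B$ from degree 2 to degree 1 and from degree 4 to degree 3, and zero elsewhere. Then $d\eta+\eta d=x_1-x_3$.

Cut $L$ into cups, the braid $\sigma_+^4\otimes\mathrm{id}$, and caps. The endomorphism complex of each piece has cohomology only in degree zero. So the homotopy that $Z$ assigns to the passage of the handle through a piece is determined, up to homotopy, by its endpoints. It is $\pm2\eta$ for the passage through $\sigma_+^4$, and zero for the other passages. Since $Z$ respects composition coherently, the loop acts by the closure of $\pm2\eta$.

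Closing the braid sets $x_3=x_1=x$ and $x_4=x_2=-x$, and turns $B$ into $A=k[x]/(x^2)$. The last three differentials become $0,\ 2x,\ 0$. So $H^4=A$ and $H^3=A/(2x)$. The loop acts from $H^4$ to $H^3$ by $\pm2$ times the quotient map, which is nonzero. ∎

In particular, the coherent functor does not factor through the ordinary category of links and isotopy classes of cobordisms.
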